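# Lower bounds on Stark widths and the Oppenheimer exponent for many-electron atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every discrete eigenstate of an $N$-electron atom or molecule in a weak constant electric field $F$ decays within time $\exp((\frac43\kappa^3+o(1))/F)$. Here $\kappa<\infty$ is the decay rate of the field-free electron density. For atoms this gives an exponential lower bound on the widths of the Stark resonances. The bound is sharp for the ground state of helium and of all bound two-electron ions, where we obtain Oppenheimer's law $F\log\Gamma\to-\frac43I^{3/2}$, with $I$ the ionization energy. We prove the same law for highly charged ions with at most eleven electrons, and for infinitely many larger electron numbers.

## 1. The problem and the results

On $\mathcal H=\bigwedge^N L^2(\mathbb R^3;\mathbb C^2)$ consider
$$
H_F=\sum_{i=1}^N\bigl(-\Delta_i+V(x_i)-Fy_i\bigr)+\sum_{i<j}\frac1{|x_i-x_j|},
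\qquad V(x)=-\sum_l\frac{Z_l}{|x-R_l|}.
$$
There are finitely many nuclei, $Z_l>0$, $F\ge0$, and $y_i$ is the first coordinate of $x_i$. The operator is essentially self-adjoint on the space $\mathcal D$ of smooth compactly supported elements of $\mathcal H$ [RS, Theorem X.38].

Let $E_j$ be the bottom of the spectrum for $j$ electrons without field, with $E_0=0$. Fix an eigenvalue $E<E_{N-1}$ of $H_0$. Let $P$ be its eigenprojection, which has finite rank, and put $I=E_{N-1}-E$.

For an atom, the field turns $E$ into resonances $z_F\to E$, of width $\Gamma=-2\operatorname{Im}z_F$. The theory of tunnel ionization [O, ADK] predicts, for ground states,
$$
\Gamma=\exp\Bigl(-\frac{4I^{3/2}+o(1)}{3F}\Bigr),\qquad F\to0. \tag{1.1}
$$

### Previous results

- Harrell and Simon [HaS] proved (1.1), with the prefactor, for hydrogen. Their proof separates variables.
- Herbst and Simon [HS] constructed the resonances of many-electron atoms.
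- Sigal [S1] and Wang [W] proved exponential *upper* bounds on $\Gamma$ for $N$-body systems.
- Sigal [S2] and Herbst, Møller and Skibsted [HMS] proved absence of eigenvalues for $F>0$. This gives $\Gamma>0$, without a rate.

To my knowledge, no quantitative lower bound on $\Gamma$ was known for any atom with $N\ge2$, and (1.1) was open even for helium.

### New results

Define
$$
\kappa(\psi)=\sup\{k\ge0:e^{ky_1}\psi\in L^2\},\qquad
\kappa=\sup_{0\ne\psi\in\operatorname{Ran}P}\kappa(\psi),
$$
$$
I_*=\min_{1\le j\le N}\frac{E_{N-j}-E}{\sqrt j}\in(0,I],\qquad
p_F(T,\psi)=\frac1T\int_0^\infty e^{-t/T}\|Pe^{-itH_F}\psi\|^2\,dt .
$$

**Theorem 1 (lifetimes of atoms and molecules).** We have $\kappa<\infty$. Let $T=e^{c/F}$ with $c>0$, and let $F\to0$.

(a) If $c>\frac43\kappa^3$, then $p_F(T,\psi)\to0$ uniformly over unit vectors $\psi\in\mathcal H$.

(b) If $c<\frac43I_*^{3/2}$, then $\sup_{|t|\le T}\|(1-P)e^{-itH_F}P\|\to0$.

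**Theorem 2 (widths).** For an atom, with any $N$, $Z$ and $E<E_{N-1}$, every resonance $z_F\to E$ satisfies
$$
\exp\Bigl(-\frac{4\kappa^3+o(1)}{3F}\Bigr)\le\Gamma\le\exp\Bigl(-\frac{4I_*^{3/2}-o(1)}{3F}\Bigr).
$$
Moreover $\kappa^2\le N|E|$.

**Theorem 3 (sharpness).** Let $E=E_N<E_{N-1}$. Then $\kappa^2=I_*=I$ in each of these cases:

(i) $N\le2$, with arbitrary nuclei.

(ii) There is one nucleus, $Z\ge Z_0(N)$, and either $N\le11$ or one of $N$, $N-1$ is a closed-shell number $2,10,28,60,\dots$

For atoms in these cases, (1.1) holds. Furthermore, for atoms with any fixed $N$, we have $I_*=I$ for large $Z$, and $\kappa^2/I\to1$ as $Z\to\infty$.

The main new statements are Theorem 1(a), the lower bound in Theorem 2, and the resulting law (1.1). The upper bound is of the type proved in [S1], and we include a proof for completeness. The decay rate in (i) is known [AHHM, CS]. In (ii), Goto [G] recently obtained the decay rate for $N=3$.

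We do not obtain the prefactor in (1.1). We also do not prove $\kappa^2=I$ for neutral atoms with $N\ge3$, although the lower bound of Theorem 2 holds for them.

### Method

We follow the scheme that Martinez and Nédélec [MN] used for the Helmholtz resonator.

1. The width controls the state in a distant shell.
2. If the width were too small, a Carleman estimate would carry the excess smallness inward.
3. This contradicts the decay of the unperturbed eigenfunction.

Here the neck of the resonator becomes the tunnelling barrier. The difficulty is that the other electrons remain near the Coulomb singularities, where no semiclassical estimate applies. We therefore carry out the first two steps with multipliers for which the electron repulsion has a favourable sign.

This use of repulsion goes back to Lavine [La]. See also [LL], and [G] for a radial version without field. Exponential weights in virial identities are used in [FHHH].

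## 2. Two identities

Constants $C$ are independent of $F$, which is small. We write $\partial_i=\partial/\partial y_i$, and $V'$ for the derivative of $V$ in the field direction. Fix $y_*\ge1$ and $C_0$ such that $|V'(x_i)|\le C_0y_i^{-2}$ for $y_i\ge y_*$. Eigenfunctions in $\operatorname{Ran}P$ decay exponentially [A], so $\|(H_F-E)P\|\le CF$.

Let $u\in\mathcal D$, $|\lambda-E|\le1$ and $g=(H_F-\lambda)u$.

**Energy.** For a bounded real Lipschitz function $\zeta$, integration by parts gives
$$
\langle\zeta u,(H_F-\lambda)\zeta u\rangle=\operatorname{Re}\langle\zeta^2u,g\rangle+\int|\nabla\zeta|^2|u|^2. \tag{2.1}
$$
Coulomb potentials are infinitesimally form bounded. Hence, for $0<\delta\le1$,
$$
\int\zeta^2|\nabla u|^2\le(1+\delta)F\int\zeta^2\sum_i(y_i)_+|u|^2+2|\langle\zeta^2u,g\rangle|+C_\delta\int(\zeta^2+|\nabla\zeta|^2)|u|^2. \tag{2.2}
$$

**Momentum.** Call a smooth real function $m(y_1,\dots,y_N)$ *admissible* if $\partial_im=h\,b(y_i)$, where $h\ge0$ is a function independent of $i$ and $b\ge0$ is nondecreasing. Write $m''$ for its Hessian, and put
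$$
Q_m(u)=\int4m''(\nabla u,\nabla\bar u)+\int\Bigl[2\sum_i\partial_im\,\bigl(F-V'(x_i)\bigr)-\Delta^2m\Bigr]|u|^2 .
$$
For admissible $m$,
$$
Q_m(u)\le2\operatorname{Re}\langle g,\,2\nabla m\cdot\nabla u+(\Delta m)u\rangle. \tag{2.3}
$$
Indeed, the right side is the expectation of the commutator $[H_F,2\nabla m\cdot\nabla+\Delta m]$. The Coulomb gradients are locally integrable, so integration by parts shows that this expectation equals
$$
Q_m(u)+2\sum_{i<j}\int h\,\frac{(b(y_i)-b(y_j))(y_i-y_j)}{|x_i-x_j|^3}|u|^2 .
$$
The last sum is nonnegative.

## 3. The estimate in a distant shell

Fix $c>0$ and put $\varepsilon=e^{-c/F}$. A *quasimode* is a function $u\in\mathcal D$ with $\|u\|\le2$ and $\|(H_F-\lambda)u\|\le2\varepsilon$, where $|\lambda-E|\le1$. The following is our analogue of [MN, Proposition 4.1].

**Proposition 4.** Fix $0<\gamma<1$. For small $F$ there is a smooth symmetric function $0\le\chi\le1$, equal to $1$ on $\{\max_i y_i\le F^{-3}\}$, such that
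$$
Q_m(\chi u)\le4\varepsilon^\gamma\bigl(\|\nabla m\|_\infty+\|\Delta m\|_\infty\bigr) \tag{3.1}
$$
for every quasimode $u$ and every admissible $m$.

*Proof.* **Step 1: an escape function.** Put $Y=F^{-3}$, $L=F^{-4}$ and
$$
a(y)=F^{-1}\log(1+e^{F(y-Y)}),\qquad b=aa',
$$
$$
r=\Bigl(L^2+\sum_ia(y_i)^2\Bigr)^{1/2},\qquad \sigma=\sum_ib(y_i).
$$
The function $a$ is positive, increasing and convex. It satisfies $a'\le\min(1,Fa)$, $|a^{(j+1)}|\le C_jF^ja'$, $a\ge y-Y$ and $a-b\le1/F$. Thus $b$ is increasing, and
$$
|b^{(j)}|\le C_jF^jb,\qquad y_+\le b(y)+2Y,\qquad b(y)\le F^{-1}e^{1-1/F^2}\quad\text{for }y\le1/F. \tag{3.2}
$$
The function $r$ is convex, and $\partial_ir=b(y_i)/r$. Moreover
$$
|\nabla r|\le\min(1,\sigma/r),\qquad \sigma\le\sqrt N\,r,\qquad |\partial^\alpha r|\le C_\alpha F^{|\alpha|-1}\sigma/r\quad(\alpha\ne0). \tag{3.3}
$$
The last bound follows by differentiating $b(y_i)/r$ and using $1/r\le F$.

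Inequality (2.2) with $\zeta=r^{-1/2}$, followed by Hardy's inequality, gives
$$
\int r^{-1}\Bigl(|\nabla u|^2+\sum_i|V'(x_i)|\,|u|^2\Bigr)\le C. \tag{3.4}
$$

**Step 2: the multiplier.** Choose $\beta$ with $\gamma<2\beta<1$. Put
$$
w(r)=r^{-\beta}(1+\varepsilon^2r)^{-1},\qquad h=w(r)/r,\qquad m_0=\int_L^rw(s)\,ds.
$$
Then $\partial_im_0=h\,b(y_i)$, so $m_0$ is admissible. We have $|w^{(j)}|\le C_jw/r^j$, so (3.3) gives $|\Delta m_0|\le C$ and $|\Delta^2m_0|\le CF^3h\sigma$. Also
$$
w\sqrt r\le\varepsilon^{2\beta-1},\qquad 0\le-w'\le\beta h+\varepsilon^{2\beta}/r.
$$

Apply (2.3) to $m_0$. By (3.4), its right side is at most $C\varepsilon^{2\beta}$. On the left, convexity of $r$ gives $m_0''\ge w'|\nabla r|^2\,\mathrm{Id}$. Where $y_i\ge1/F$, we have $|V'(x_i)|\le C_0F^2$. Where $y_i\le1/F$, the $i$-th nuclear term contributes $O(\varepsilon)$, by (3.2) and (3.4). Therefore
$$
(2F-CF^2)\int h\sigma|u|^2\le4\beta\int h|\nabla r|^2|\nabla u|^2+C\varepsilon^{2\beta}. \tag{3.5}
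$$

Now use (2.2) with $\zeta=h^{1/2}|\nabla r|\le1$. We have $|\nabla\zeta|\le CF\zeta$, $\zeta^2\le h\min(1,\sigma/L)$ and $\sum_i(y_i)_+\le\sigma+2NY$. Since $FY/L=F^2$,
$$
\int h|\nabla r|^2|\nabla u|^2\le\bigl((1+\delta)F+C_\delta F^2\bigr)\int h\sigma|u|^2+C\varepsilon.
$$
Choose $\delta$ with $4\beta(1+\delta)<2$. Then (3.5) gives
$$
\int h\sigma|u|^2\le C\varepsilon^{2\beta}/F.
$$

**Step 3: the cutoff.** On $\{2L\le r\le5L\}$ some $y_i$ exceeds $Y$, so $\sigma\ge1$. Also $h\ge F^7$ there. The last estimate and (2.2), with $\zeta$ a cutoff to this shell, give
$$
\int_{3L\le r\le4L}(|u|^2+|\nabla u|^2)\le F^{-C}\varepsilon^{2\beta}.
$$
Let $\chi$ be a fixed smooth function of $r/L$, equal to $1$ for $r\le3L$ and to $0$ for $r\ge4L$. Put $v=\chi u$. Then $(H_F-\lambda)v=\chi g+[-\Delta,\chi]u$, and $\|v\|_{H^1}\le C\sqrt L$ by (3.4). Hence
$$
\int|(H_F-\lambda)v|\,(|v|+|\nabla v|)\le C\varepsilon\sqrt L+F^{-C}\varepsilon^{2\beta}\le\varepsilon^\gamma .
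$$
Applying (2.3) to $v$ proves (3.1). ∎

## 4. Crossing the barrier: proof of Theorem 1(a)

### A Carleman estimate

Let $y_0\ge y_*$, let $k\ge0$ be smooth on $[y_0,\infty)$, and put $\Phi(y)=\int_{y_0}^yk$. Let $\vartheta$ be smooth and nondecreasing, zero near $(-\infty,y_0]$ and equal to $1$ on $[y_0+1,\infty)$. Put
$$
B=\vartheta e^{2\Phi},\qquad m=\sum_i\int_{y_0}^{y_i}B.
$$
This $m$ is admissible.

**Lemma 5.** Let $\mathcal G(y)=(k^2)'-k''+F-C_0y^{-2}$. For $v\in\mathcal D$ and $F\ge0$,
$$
2N\int_{y_1>y_0+1}\mathcal G(y_1)e^{2\Phi(y_1)}|v|^2\le Q_m(v)+C\bigl(1+\|k\|_{C^2[y_0,y_0+1]}\bigr)^3e^{2\Phi(y_0+1)}\|v\|^2 .
$$

*Proof.* We have $B'\ge2kB$ and $|\partial_1v|^2\ge-k\,\partial_1|v|^2-k^2|v|^2$. Symmetry and integration by parts give
$$
Q_m(v)\ge N\int\bigl[8(k^2B)'-8k^3B-B'''+2B(F-C_0y_1^{-2})\bigr]|v|^2 .
$$
Where $\vartheta=1$, we have $B'''=(8k^3+12kk'+2k'')B$, so the bracket equals $2\mathcal GB$. The interval $[y_0,y_0+1]$ gives the error term. ∎

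### Finiteness of $\kappa$

Take $F=0$ and a normalized $\psi\in\operatorname{Ran}P$ with $\kappa(\psi)>k_0>0$. Choose $M$ with $Mk_0^2\ge C_0+1$ and $y_0:=2M\ge y_*$. For $k(y)=k_0(1-M/y)$ we have $\mathcal G\ge y^{-2}$.

By (2.2) with truncated exponential weights, $e^{k_0y_i}\nabla\psi\in L^2$. By density and Hardy's inequality, (2.3) and Lemma 5 hold for compactly supported $H^2$ functions. Apply them to radial cutoffs of $\psi$ and let the radius tend to infinity. The right side of (2.3) tends to zero, so
$$
\int_{y_1>y_0+1}y_1^{-2}e^{2\Phi(y_1)}|\psi|^2\le C(1+k_0)^3e^{2\Phi(y_0+1)}. \tag{4.1}
$$

If $\kappa(\psi)=\infty$, we can let $k_0\to\infty$ with $M$ fixed. Since $k\ge k_0/2$, (4.1) forces $\psi=0$ for $y_1>y_0+2$. But $\psi$ is real analytic on the complement of the collision set, which is connected. Thus $\psi=0$, a contradiction.

The sets $\{\psi\in\operatorname{Ran}P:\kappa(\psi)\ge k_0\}$ are nested subspaces of a finite-dimensional space. So $\kappa(\psi)$ takes finitely many values, and $\kappa<\infty$.

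### No spectral concentration

**Proposition 6.** If $c>\frac43\kappa^3$, then $\sup_{\lambda\in\mathbb R}\|P\,1_{[\lambda-\varepsilon,\lambda+\varepsilon]}(H_F)\|\to0$.

*Proof.* Suppose not. Since $\mathcal D$ is a core, along a sequence $F\to0$ there are $u_F\in\mathcal D$ and $\lambda_F\in\mathbb R$ with
$$
\|u_F\|\le2,\qquad\|(H_F-\lambda_F)u_F\|\le2\varepsilon,\qquad\|Pu_F\|\ge c_1>0.
$$
The bound $\|(H_F-E)P\|\le CF$ implies $\lambda_F\to E$. Pass to a weak limit $\psi$ of $u_F$. Then $P\psi\ne0$, and testing against $\mathcal D$ gives $H_0\psi=E\psi$.

For $0<\delta<\frac12$ and $s\ge0$ define
$$
K(s)=\Bigl[\delta\log\Bigl(1+\exp\frac{\kappa^2-(1-\delta)s}{\delta}\Bigr)\Bigr]^{1/2}.
$$
This function is positive and decreasing, with bounded derivatives. It satisfies $K(0)>\kappa$ and $(K^2)'\ge-(1-\delta)$. By dominated convergence, $\int_0^\infty K\to\frac23\kappa^3$ as $\delta\to0$. Fix $\delta$ and $\gamma<1$ with $2\int_0^\infty K<\gamma c$.

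Choose $M$ with $MK(1)^2\ge C_0+1$ and $y_0:=2M\ge y_*$. Put
$$
k(y)=K(Fy)(1-M/y).
$$
For $y\ge y_0$ we have $k''\le CF^2$ and $(k^2)'\ge-(1-\delta)F+MK(Fy)^2y^{-2}$. Therefore, for small $F$,
$$
\mathcal G(y)\ge\delta F-CF^2+\bigl(MK(Fy)^2-C_0\bigr)y^{-2}\ge y^{-2}.
$$
For $y\le1/F$, the last inequality follows from the choice of $M$. For $y\ge1/F$, it follows from $y^{-2}\le F^2$.

Since $\Phi\le F^{-1}\int_0^\infty K$, Proposition 4 gives
$$
Q_m(\chi u_F)\le C\exp\Bigl(\frac{2\int_0^\infty K-\gamma c}{F}\Bigr)\le C.
$$
Lemma 5 now yields
$$
\int_{y_1>y_0+1}y_1^{-2}e^{2\Phi(y_1)}|\chi u_F|^2\le C.
$$
As $F\to0$, $\Phi(y)$ converges locally uniformly to $K(0)\bigl(y-y_0-M\log(y/y_0)\bigr)$. Weak lower semicontinuity on compact sets, followed by monotone convergence, gives
$$
\int_{y_1>y_0+1}y_1^{-2-2MK(0)}e^{2K(0)y_1}|\psi|^2<\infty .
$$
Hence $\kappa(\psi)\ge K(0)>\kappa$, a contradiction. ∎

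*Proof of Theorem 1(a).* Let $\varphi\in\operatorname{Ran}P$ and $\psi\in\mathcal H$ be unit vectors. Put $\nu(J)=\langle\varphi,1_J(H_F)\psi\rangle$ and $J_j=[j\varepsilon,(j+1)\varepsilon)$. Since $T=1/\varepsilon$,
$$
\frac1T\int_{\mathbb R}e^{-|t|/T}|\langle\varphi,e^{-itH_F}\psi\rangle|^2dt
=\iint\frac{2\,d\nu(\lambda)\,d\bar\nu(\lambda')}{1+T^2(\lambda-\lambda')^2}
\le C\sum_j|\nu|(J_j)^2 .
$$
We have $|\nu|(J)\le\|1_J(H_F)\varphi\|\,\|1_J(H_F)\psi\|$. So the last sum is at most $\sup_j\|P1_{J_j}(H_F)\|^2$, which tends to zero. Sum over an orthonormal basis of $\operatorname{Ran}P$. ∎

## 5. Survival: proof of Theorem 1(b)

Choose $0<\ell_1<\ell_2<\ell_3<I_*$ with $c<2S$, where $S=\frac23\ell_1^{3/2}$. Put $d=I_*-\ell_3$ and $\delta=d/(4N)$. Let $a_0$ be smooth and convex, zero for $s\le\delta$ and equal to $s-2\delta$ for $s\ge3\delta$. Define
$$
\mu=\Bigl(\sum_ia_0(Fy_i)^2\Bigr)^{1/2},\qquad
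f=\frac1F\int_0^\mu(\ell_1-s)_+^{1/2}ds,\qquad
\widetilde H=H_0-1_{\{\mu\le\ell_3\}}F\sum_iy_i .
$$
The function $\mu$ is convex and $|\nabla\mu|\le F$. On $\{\mu\ge\ell_1\}$ we have
$$
f=S/F,\qquad \sum_i\partial_i\mu\ge F/C,\qquad |\partial^\alpha\mu|\le C_\alpha F^{|\alpha|}\quad(\alpha\ne0).
$$
The operator $\widetilde H$ is also essentially self-adjoint on $\mathcal D$ and satisfies (2.1) and (2.2). The estimates derived from these below extend from $\mathcal D$ to the operator domains by closure.

**Step 1: coercivity.** There is a fixed bounded set $\Omega$ such that, for $|\lambda-E|\le\sqrt F$ and compactly supported $w\in\mathcal H\cap H^1$,
$$
\langle w,(\widetilde H-\lambda-|\nabla f|^2)w\rangle\ge\tfrac d4\|w\|^2-C\|w\|_{L^2(\Omega)}^2 . \tag{5.1}
$$

To prove this, take a smooth partition $\chi_0^2+\chi_1^2=1$ on $\mathbb R^3$ at scale $R$, with $\chi_0=1$ for $|x|\le R$ and $\chi_0=0$ for $|x|\ge2R$. Localize with
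$$
J_\Lambda=\prod_{i\in\Lambda}\chi_1(x_i)\prod_{i\notin\Lambda}\chi_0(x_i),\qquad\Lambda\subset\{1,\dots,N\}.
$$
The IMS localization error is $O(R^{-2})$.

Suppose $|\Lambda|=j\ge1$. The function $J_\Lambda w$ is antisymmetric in the other $N-j$ electrons. On it, the form of $H_0$ is therefore at least
$$
E_{N-j}-C/R\ge E+\sqrt j\,I_*-C/R.
$$
If $2FR\le\delta$, then $F\sum_i y_i\le\sqrt j\,\mu+2N\delta$ on its support. Hence, on that support,
$$
1_{\{\mu\le\ell_3\}}F\sum_iy_i+|\nabla f|^2\le\sqrt j\,\ell_3+d/2 .
$$
Taking $R$ large and then $F$ small proves (5.1), with $\Omega=\{\max_i|x_i|\le2R\}$. Note that $f=0$ on $\Omega$.

**Step 2: eigenfunctions of $\widetilde H$.** Let $\widetilde P=1_{[E-\sqrt F,E+\sqrt F]}(\widetilde H)$. By (5.1) and the relative compactness of $1_\Omega$, the spectrum in this interval is discrete.

Let $\varphi\in\operatorname{Ran}\widetilde P$ be a normalized eigenfunction, with eigenvalue $\lambda$. By (2.1) and (5.1), $\int_{|x|>2M}|\varphi|^2\le C/M^2$ for large $M$. By (2.2), $\varphi$ is bounded in $H^1_{\rm loc}$. So as $F\to0$ these eigenfunctions have norm-convergent subsequences, with limits in $\operatorname{Ran}P$. Hence $\operatorname{rank}\widetilde P\le\operatorname{rank}P$ for small $F$.

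On the other hand, $\|(\widetilde H-E)P\|\le CF$ gives $\|(1-\widetilde P)P\|\le C\sqrt F$. Therefore $\|\widetilde P-P\|\to0$.

Following Agmon [A], use (2.1) and (5.1) with $\zeta=e^{f-S/F}$. This gives
$$
\int_{\mu\ge\ell_1}|\varphi|^2\le Ce^{-2S/F}.
$$
Let $0\le\xi\le1$ be a smooth function of $\mu$, equal to $1$ for $\mu\le\ell_2$ and to $0$ for $\mu\ge\ell_3$. Then
$$
q:=(H_F-\lambda)\xi\varphi=[-\Delta,\xi]\varphi
$$
is supported in $\{\ell_2\le\mu\le\ell_3\}$. By (2.2), $\|q\|\le Ce^{-S/F}$.

**Step 3: quasimodes are small on the support of $q$.** Let $u$ be a quasimode with this $\lambda$, and let $v=\chi u$ be as in Proposition 4. Use (2.1) and (5.1) with $\zeta=\xi e^{f-S/F}$. Since $e^{-2S/F}\le\varepsilon$,
$$
\int_{\ell_1\le\mu\le\ell_2}|u|^2\le C\varepsilon+CF^2\int_{\ell_2\le\mu\le\ell_3}|u|^2 .
$$

Next take $m=F^{-1}G(\mu)$, where $G$ is smooth and convex, $G=0$ on $(-\infty,\ell_1]$, and $G'=1$ on $[\ell_2,\infty)$. This $m$ is convex and admissible, and $|\Delta^2m|\le CF^31_{\{\mu\ge\ell_1\}}$. Wherever $\partial_im\ne0$, we have $y_i\ge\delta/F$ and so $|V'(x_i)|\le CF^2$. Thus (3.1) gives
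$$
\int_{\mu\ge\ell_2}|v|^2\le C\varepsilon^\gamma/F+CF^2\int_{\mu\ge\ell_1}|v|^2 .
$$
Since $v=u$ on $\{\mu\le\ell_3\}$, we can add the two estimates and absorb the $F^2$ terms:
$$
\int_{\ell_1\le\mu\le\ell_3}|u|^2\le C\varepsilon^\gamma/F. \tag{5.2}
$$

**Step 4: conclusion.** Put $u=-i\varepsilon(H_F-\lambda-i\varepsilon)^{-1}\xi\varphi$. Then $\|u\|\le1$, and
$$
(H_F-\lambda)u=i\varepsilon(u-\xi\varphi)
$$
has norm at most $\varepsilon$. By density, (5.2) holds for $u$. The spectral theorem gives the first equality in
$$
\|u-\xi\varphi\|^2=\operatorname{Re}\langle\xi\varphi,\xi\varphi-u\rangle
\le\varepsilon^{-1}|\langle q,u\rangle|\le CF^{-1/2}e^{-S/F}\varepsilon^{\gamma/2-1}.
$$
Since $c<2S$, the right side tends to zero if $\gamma$ is close to $1$. For $|t|\le1/\varepsilon$ it follows that
$$
\|e^{-it(H_F-\lambda)}\varphi-\varphi\|\le2\|u-\varphi\|+\|u-\xi\varphi\|\to0 .
$$
Apply this to an orthonormal eigenbasis of $\operatorname{Ran}\widetilde P$, and use $\|\widetilde P-P\|\to0$. ∎

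## 6. Resonances: proof of Theorem 2

Put the nucleus at the origin. Let $W$ be the total Coulomb potential and $X=\sum_iy_i$. For a fixed small $\theta>0$, the resonances are the eigenvalues of
$$
H_F(\theta)=-e^{-2i\theta}\Delta+e^{-i\theta}W-e^{i\theta}FX .
$$
Put $A_F=ie^{-i\theta}(H_F(\theta)-E)=A_0-iFX$. We use the following standard facts.

- ([Ba]; [RS, §§XIII.10–11].) In $\mathcal H$, the spectrum of $H_0(\theta)$ consists of the eigenvalues of $H_0$ below $E_{N-1}$ and a subset of $E_{N-1}+\{-2\theta\le\arg z\le0\}$. Each $\psi\in\operatorname{Ran}P$ has an exponentially decaying complex dilate $\psi_\theta$. These dilates form the range of the Riesz projection $\Pi_0$ at $E$.
- ([He, HS].) For $F>0$, the operator $-A_F$, with domain $D(\Delta)\cap D(X)$, generates a strongly continuous semigroup. For $\psi,\psi'\in\operatorname{Ran}P$ and $\operatorname{Im}z>0$,
$$
\langle\psi',(H_F-z)^{-1}\psi\rangle=\langle\psi'_{-\theta},(H_F(\theta)-z)^{-1}\psi_\theta\rangle. \tag{6.1}
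$$

The next lemma is the stability theorem of [HS]. We give a proof in $\mathcal H$, because $E$ may be an embedded eigenvalue when antisymmetry is dropped.

**Lemma 7.** There are projections $\Pi_F$, commuting with $H_F(\theta)$, such that $\|\Pi_F-\Pi_0\|\to0$. The eigenvalues on $\operatorname{Ran}\Pi_F$ tend to $E$. On $\operatorname{Ran}(1-\Pi_F)$, the resolvent is uniformly bounded in a fixed disc about $E$.

*Proof.* The operator $A_0$ is sectorial, and $\|\nabla e^{-tA_0}\|\le Ct^{-1/2}$ for bounded $t$. The difference $e^{-iFtX}A_0e^{iFtX}-A_0$ is a first-order operator whose coefficients are independent of $x$ and of size $O(F)$. Duhamel's formula therefore gives, for bounded $t$,
$$
\|e^{-tA_F}-e^{iFtX}e^{-tA_0}\|=O(F).
$$

Let $\Pi$ be the finite-rank Riesz projection of $H_0(\theta)$ for the eigenvalues $\le E$, and let $\Pi'=1-\Pi$. The description of the spectrum gives $\|e^{-tA_0}\Pi'\|\to0$ as $t\to\infty$. Fix $t$ so large that the second term of
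$$
M_F=e^{-tA_0}\Pi+\Pi'e^{iFtX}e^{-tA_0}\Pi'
$$
has norm at most $\frac12$. Since $\Pi$ has finite rank and $e^{iFtX}\to1$ strongly, $\|e^{-tA_F}-M_F\|\to0$.

The number $1$ is an isolated eigenvalue of $M_F$, with projection $\Pi_0$ and uniformly bounded reduced resolvent. Bounded perturbation theory gives Riesz projections $\Pi_F\to\Pi_0$ of $e^{-tA_F}$, again with uniformly bounded reduced resolvent near $1$. These projections commute with the semigroup. On $\operatorname{Ran}(1-\Pi_F)$, for small $|z|$,
$$
(A_F-z)^{-1}=(1-e^{-t(A_F-z)})^{-1}\int_0^te^{-s(A_F-z)}ds
$$
is uniformly bounded. Finally, $A_F\Pi_F\psi_\theta=-iF\Pi_FX\psi_\theta=O(F)$, so $A_F=O(F)$ on $\operatorname{Ran}\Pi_F$. ∎

Let $z_F\to E$ be a resonance. The map $\psi\mapsto\Pi_F\psi_\theta$ is an isomorphism from $\operatorname{Ran}P$ onto $\operatorname{Ran}\Pi_F$. Choose a unit vector $\psi_F$ whose image is an eigenvector for $z_F$. By (6.1) and Lemma 7, for $z$ in the upper half of a fixed disc about $E$,
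$$
P(H_F-z)^{-1}\psi_F=\frac{\psi_F+o(1)}{z_F-z}+O(1). \tag{6.2}
$$
In particular $\Gamma\ge0$. Plancherel's theorem gives
$$
p_F(T,\psi_F)=\frac1{2\pi T}\int_{\mathbb R}\Bigl\|P\Bigl(H_F-\lambda-\frac i{2T}\Bigr)^{-1}\psi_F\Bigr\|^2d\lambda .
$$
Outside a fixed neighbourhood of $E$, the identity
$$
(H_F-z)^{-1}\psi_F=(E-z)^{-1}\bigl[\psi_F-(H_F-z)^{-1}(H_F-E)\psi_F\bigr]
$$
shows that the contribution is $O(T^{-1}+F^2)$. Inside the neighbourhood, insert (6.2) and integrate. For $T=e^{c/F}$ we obtain
$$
p_F(T,\psi_F)=\frac1{1+\Gamma T}+o(1).
$$

If $c>\frac43\kappa^3$, Theorem 1(a) gives $\Gamma T\to\infty$. If $c<\frac43I_*^{3/2}$, Theorem 1(b), applied with a slightly larger $c$, gives $\Gamma T\to0$. This proves both bounds on $\Gamma$.

It remains to bound $\kappa$. For atoms,
$$
\kappa(\psi)=\sup\{k:e^{k|x_1|}\psi\in L^2\}. \tag{6.3}
$$
Indeed, $\operatorname{Ran}P$ is finite-dimensional and rotation invariant. So on each sphere $|x_1|=r$, the one-electron density of $\psi$ is a nonnegative spherical polynomial of degree bounded independently of $r$. Its integral over the sphere is therefore at most a constant times its integral over any fixed angular cap. Small caps about the field direction give (6.3).

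By [FHHH], $e^{k|x|}\psi\notin L^2(\mathbb R^{3N})$ when $k^2>|E|$ and $\psi\neq0$. Since $|x|\le\sqrt N\max_i|x_i|$, we get $\kappa^2\le N|E|$. ∎

## 7. Sharpness: proof of Theorem 3

The two parts of Theorem 1 imply $I_*\le\kappa^2$. So in cases (i) and (ii) it suffices to prove $I_*=I$ and $\kappa^2\le I$.

### Case (i)

Let $N=2$. Dropping the repulsion gives $E\ge2E_1$, that is, $-E\ge2I$. Hence $I_*=I$.

The ground state is the spin singlet times a continuous, strictly positive function $\psi$. Let $k>\sqrt I$ and $0<2\delta<\min(k^2-I,I)$. Choose a ball $\{|x|<D\}$ containing the nuclei, so large that the positive Dirichlet ground state $\varphi$ of $-\Delta+V$ in it has energy at most $E_1+\delta$. Choose $D'$ such that $|V(x_1)|+|x_1-x_2|^{-1}\le\delta$ on
$$
U=\{|x_1|>D',\ |x_2|<D\}.
$$
The function $f=\eta\,|x_1|^{-1}e^{-k|x_1|}\varphi(x_2)$ satisfies $(H_0-E)f\le0$ in $U$. For small $\eta>0$, we have $f\le\psi$ on $\partial U$. On $H_0^1(U)$ we have $H_0-E\ge I-\delta>0$. Testing with $(f-\psi)_+$ gives $\psi\ge f$ in $U$, so $\kappa\le k$.

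For $N=1$, omit the variable $x_2$.

### Large nuclear charge

After scaling, the field-free operator is
$$
\sum_i\bigl(-\Delta_i-|x_i|^{-1}\bigr)+\alpha\sum_{i<j}|x_i-x_j|^{-1},\qquad\alpha=1/Z.
$$
We use the scaled quantities from now on. At $\alpha=0$, ground states fill the hydrogen levels $-1/(4n^2)$, which have multiplicity $2n^2$. Hence $E_{N-j}-E_N\ge jI>0$ at $\alpha=0$. By continuity, $I_*=I$ for small $\alpha$.

By regular perturbation theory, normalized ground states $\psi_\alpha$ with $N$ electrons and $\varphi_\alpha$ with $N-1$ electrons converge, along subsequences, to noninteracting ground states $\psi_0$ and $\varphi_0$.

The constant in (4.1) does not depend on the strength of the repulsion. So if $\kappa(\psi_\alpha)>k_0$ along the sequence, then $\kappa(\psi_0)\ge k_0$. But $\kappa(\psi_0)=1/(2n)=\lim_{\alpha\to0}\sqrt I$, where $n$ is the outermost occupied shell. This proves $\kappa^2/I\to1$ for every $N$.

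For the exact equality, put $k=\sqrt I$ and $g_\alpha(x)=\langle\varphi_\alpha,\psi_\alpha(x,\cdot)\rangle$.

**Lemma 8.** If $\kappa(\psi_\alpha)>k$ along the sequence, then $g_0=0$.

*Proof.* Write $r=|x_1|$ and $\nu=1/(2k)$. On functions antisymmetric in electrons $2,\dots,N$, the operator minus $E$ is at least $I-1/r$.

Use (2.1) with $\zeta=r^{-\nu-1/2}e^{kr}$ for $r\ge1$, and $\zeta$ constant for $r\le1$. This is justified by truncation, since $\zeta\psi_\alpha\in L^2$ by (6.3). For $r\ge1$,
$$
I-\frac1r-\frac{|\nabla\zeta|^2}{\zeta^2}=\frac kr-\frac{(\nu+\frac12)^2}{r^2}.
$$
Hence, uniformly in $\alpha$,
$$
\int_{r>1}r^{-2\nu-2}e^{2kr}|\psi_\alpha|^2\le C. \tag{7.1}
$$

Put $Z_\alpha=1-\alpha(N-1)$. Projecting the eigenvalue equation on $\varphi_\alpha$ gives
$$
\Bigl(-\Delta-\frac{Z_\alpha}{|x|}+k^2\Bigr)g_\alpha=\alpha s,\qquad
s(x)=\sum_{j\ge2}\Bigl\langle\Bigl(\frac1{|x|}-\frac1{|x-x_j|}\Bigr)\varphi_\alpha,\ \psi_\alpha(x,\cdot)\Bigr\rangle .
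$$
The difference of Coulomb terms is at most $|x|^{-2}\bigl(|x_j|+|x_j|^2/|x-x_j|\bigr)$ in absolute value. The functions $\varphi_\alpha$ decay exponentially in $H^1$, uniformly in $\alpha$, because their ionization energies stay bounded away from zero [A]. Hardy's inequality thus gives
$$
|s(x)|\le C|x|^{-2}\|\psi_\alpha(x,\cdot)\|.
$$

Fix a spin state and a spherical harmonic of degree $l$. Let $G(r)/r$ and $s_l(r)/r$ be the corresponding coefficients of $g_\alpha$ and $s$. Then, using (7.1),
$$
-G''+\Bigl(\frac{l(l+1)}{r^2}-\frac{Z_\alpha}r+k^2\Bigr)G=\alpha s_l,\qquad
\int_1^\infty r^{2-2\nu}e^{2kr}|s_l|^2dr\le C.
$$

Fix $r_0>1$. Let $U$ solve the homogeneous equation with $U(r_0)=0$ and $U'(r_0)=1$. The standard asymptotics of Whittaker functions give $|U|+|U'|\le Cr^{-Z_\alpha\nu}e^{kr}$ for $r\ge r_0$, uniformly for small $\alpha$.

Multiply the equation by $U$ and integrate from $r_0$. By (6.3) and (2.2), $e^{k'r}G$ and $e^{k'r}G'$ lie in $L^2(1,\infty)$ for some $k'>k$. So the boundary term at infinity vanishes along a sequence. Therefore
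$$
|G(r_0)|=\alpha\Bigl|\int_{r_0}^\infty Us_l\,dr\Bigr|
\le C\alpha\Bigl(\int_1^\infty r^{-2+2\nu\alpha(N-1)}dr\Bigr)^{1/2}\le C\alpha .
$$
Since $g_\alpha\to g_0$ in $L^2$, we get $g_0=0$ for $|x|>1$. As $g_0$ is a finite combination of hydrogen orbitals, $g_0=0$. ∎

### Case (ii)

Suppose $\kappa^2>I$ along a sequence $\alpha\to0$. We contradict Lemma 8 by arranging $g_0\ne0$.

If $N$ or $N-1$ is a closed-shell number, any limits satisfy $\psi_0=\eta\wedge\varphi_0$ for some orbital $\eta$. Hence $g_0\ne0$. This covers $N=3,10,11$ in particular.

For $4\le N\le9$ we use the theorem of Friesecke and Goddard [FG, Theorem 3.1 and Tables 1–2]. It gives two facts for $j\le9$ electrons.

1. For large $Z$, the ground space is irreducible under spatial and spin rotations.
2. As $Z\to\infty$, the ground space converges to a space containing a unit vector within distance $\frac14$ of the Slater determinant of the first $j$ orbitals in the list
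$$
1s{\uparrow},\ 1s{\downarrow},\ 2s{\uparrow},\ 2s{\downarrow},\ 2p_3{\uparrow},\ 2p_1{\uparrow},\ 2p_2{\uparrow},\ 2p_3{\downarrow},\ 2p_1{\downarrow}.
$$

The distance bound holds because the largest mixing coefficient in their table has modulus $0.2310\ldots$

By (6.3), the ground states with $\kappa(\psi)>k$ form an invariant subspace. By the first fact, this is the whole ground space. We may therefore choose $\psi_\alpha$ and $\varphi_\alpha$ converging to the vectors in the second fact. If $\eta$ is the $N$-th orbital of the list, then
$$
|\langle\eta\wedge\varphi_0,\psi_0\rangle|\ge1-\tfrac14-\tfrac14>0 .
$$
So $g_0\ne0$, which completes the proof. ∎
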